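\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\done}{\hfill\qedsymbol\medskip}

\begin{document}

\title{A closed formula for the degrees of the secant varieties of an arbitrary threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

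\begin{abstract}
The degrees of the secant varieties of a smooth projective variety are Segre numbers of tautological bundles on the principal components of its Hilbert schemes of points. For surfaces they are given by Lehn's formula. We prove the corresponding formula for threefolds, with no hypothesis on the canonical class or on the number of points. All seven universal series are found in closed form, in terms of theta functions, MacMahon's function, and two further infinite products. The proof starts from the Jacobi identity and trace syzygies of commuting symmetric matrices, and uses them to compare Gorenstein subschemes of affine $3$-space with instantons of rank two.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth projective complex threefold, and $L$ a line bundle on $X$. The \textbf{principal component} of the Hilbert scheme $\Hilb^d(X)$ is the closure of the locus of $d$ distinct points. It carries the \textbf{tautological bundle} $L^{[d]}$, with fiber $H^0(L|_Z)$ at the subscheme $Z$. On the bundle of one-dimensional quotients of $L^{[d]}$ over this component, we form the \textbf{Segre number}
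\[
 N_d(X,L)=\int_{\mathbb{P}(L^{[d]})}c_1(\mathcal{O}(1))^{4d-1},\qquad N_0=1.
\]
If $L$ is $(2d-1)$-very ample, then $N_d$ is the degree of the $d$-th \textbf{secant variety} of $X$, the closure of the union of the spans of $d$ points.

For surfaces, the generating series of the analogous numbers was conjectured by Lehn \cite{Lehn}, and proved by Voisin \cite{Voisin} and Marian, Oprea and Pandharipande \cite{MOP}. The Hilbert scheme is smooth in that case. Its border basis charts are cut out by the entries of the commutator of two multiplication matrices, and Huibregtse \cite{Huib} showed that the syzygies coming from traces make these charts complete intersections. In three variables he found further syzygies, coming from the Jacobi identity. But $\Hilb^d(\A^3)$ is singular for $d\geq4$ and reducible for $d\geq78$ \cite{Iar}, so the methods used for surfaces do not apply. Rennemo \cite{Ren} proved that $N_d$ is a universal polynomial in the Chern numbers of $(X,L)$. Explicit formulas for $d\leq3$ can be found in \cite{Choi,ChoiPark}, and B\'erczi \cite{Ber} has given residue formulas that involve the equivariant classes of certain orbit closures.

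This paper determines the whole generating series. To state the result, put
\[
 \vartheta=\sum_{n\geq0}p^{n(n+1)/2},\qquad
 G=\frac1\vartheta\sum_{n\geq0}(2n+1)^2p^{n(n+1)/2},
\]
\[
 \Theta_j=\prod_{n\geq1}\Big(\frac{1-p^n}{1+p^n}\Big)^{n^j},\qquad
 \mathsf{M}(p)=\prod_{n\geq1}(1-p^n)^{-n}.
\]
Let $K$ be the canonical class of $X$, let $c_i=c_i(T_X)$, and let $H=L-K$.

\begin{thm}\label{thm:main}
For every smooth projective threefold $X$ and every line bundle $L$, the change of variable $x=-p\,\vartheta^8/G^4$ gives
\[
 \sum_{d\geq0}N_d(X,L)\,x^d
 =G^{-\chi(L)}\;\vartheta^{(H^3+Hc_2)/3}\;\mathsf{M}(p^2)^{(c_3+Kc_2)/2}\;
 \Theta_0^{\nu_0}\,\Theta_2^{\nu_2}\,\Theta_4^{\nu_4},
\]
where
\[
 \nu_0=\frac{3KH^2+K^2H+(K-H)c_2}{6},\qquad
 \nu_2=K^2H+\frac{K^3-Kc_2}{3},\qquad \nu_4=\frac{K^3}{6}.
\]
\end{thm}

The starting point is that a point of a secant variety sees only a Gorenstein subscheme, and the multiplication matrices of such a subscheme can be taken to be symmetric. Section \ref{sec:local} reduces the theorem to the computation of a series $V$ attached to $\A^3$. In Section \ref{sec:complex} we pair the Jacobi identity with a fourth symmetric matrix, and obtain a complex that computes $V$. A variant of this complex computes Nekrasov's partition function of rank two.

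Section \ref{sec:mac} finds the factor $\mathsf{M}(p^2)$. Section \ref{sec:trace} uses a trace syzygy to relate the two complexes, and Section \ref{sec:rec} turns the relation into a recursion. The factors that involve $K$ require the solution of this recursion to third order in a deformation parameter. We solve it in Section \ref{sec:SW}, by deforming the Seiberg--Witten curve, and carry out the expansion in Section \ref{sec:calc}. Section \ref{sec:end} completes the proof and gives examples. Section \ref{sec:prelim} contains preliminaries.

Several ideas are borrowed. Our complexes are of the type used for sheaves on Calabi--Yau fourfolds \cite{Nek,OT,AKL}. The corresponding integrals over orthogonal groups, and their relation to the Seiberg--Witten coupling, were studied by physicists in \cite{FMP,BGLP}. The use of cumulants follows \cite{Li,Ren,Oko}, the stratification in Section \ref{sec:mac} follows \cite{TW}, and the recursion has the form introduced by Zamolodchikov \cite{Zam}. The Hamilton--Jacobi description of deformed prepotentials goes back to \cite{LNS}.

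\section{Characters and cumulants}\label{sec:prelim}

Let $N$ be a finitely generated module over a polynomial ring, equivariant for a torus that acts on the variables with nontrivial weights $w_i$. The \textbf{character} of $N$ is the alternating sum of the weights in a free resolution, divided by $\prod(1-w_i)$. It is additive, and does not depend on the choice of ring. For $\mathbb{Z}/2$-graded modules we take the even part minus the odd part.

Our tori will have coordinates $t_i$ and $q$, and we substitute
\[
 t_i=e^{-\lambda\ep_i},\qquad q=e^{-\lambda m/2}.
\]
If $N$ has dimension at most $n$, then $\lambda^n$ times its character has a limit as $\lambda\to0$. The limit is the sum of the equivariant multiplicities of the $n$-dimensional components of the support, each counted with the generic length of $N$ \cite[\S6.6]{CG}. By the \textbf{limit} of a series $\sum F_dz^d$ we mean $\sum(\lim\lambda^{4d}F_d)z^d$. Taking limits commutes with products, and with restriction to a subtorus on which no factor of a denominator vanishes identically.

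\begin{lem}\label{lem:cum}
On a scheme over $Y^d$, suppose given a coherent sheaf $N_\pi$ for every partition $\pi$ of $\{1,\dots,d\}$, and compatible maps $N_\pi\to N_{\pi'}$ for $\pi'$ finer than $\pi$. Suppose that for every partition $\beta$ with two blocks, $N_\pi\to N_{\pi\wedge\beta}$ is an isomorphism wherever no coordinate in one block of $\beta$ equals a coordinate in the other. Then
\[
 \sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,[N_\pi]
\]
is the class of a canonical complex that is exact away from the small diagonal.
\end{lem}

\pf To each set of two-block partitions attach $N_\pi$, where $\pi$ is their common refinement. The total complex of the resulting cube has the stated class, by the crosscut theorem for the M\"obius function. A point off the small diagonal is separated by some $\beta$, and there all edges in the direction $\beta$ are isomorphisms. \done

If the character of $N_\pi$ is $\prod_{B\in\pi}a_{|B|}$, then the character of this complex is $d!$ times the coefficient of $z^d$ in $\log\sum a_dz^d/d!$.

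\begin{lem}\label{lem:wkb}
Let $\Phi$ and $T$ be series with no negative powers of $\hbar$, and let $a$ and $T$ be independent of $z$. Define $\Phi_s$ by
$e^{\Phi_s/\hbar}=\exp\big(s\,T(a-\hbar z\partial_z)/\hbar\big)\,e^{\Phi/\hbar}$.
Then $\Phi_s$ has no negative powers of $\hbar$, and $\partial_s\Phi_s\equiv T(a-z\partial_z\Phi_s)$ modulo $\hbar$.
\end{lem}

\pf One has $\partial_s\Phi_s=T(a-z\partial_z\Phi_s-\hbar z\partial_z)\cdot1$. Now expand in $s$. \done

\section{Reduction to affine $3$-space}\label{sec:local}

Let $\mathcal{E}_d$ be the direct image on $X^d$ of the restriction of $L$ to the reduced union of the $d$ graphs in $X^d\times X$. It is a subsheaf of $\bigoplus\mathrm{pr}_i^*L$. Let $\mathcal{A}_d$ be the graded subalgebra of $\Sym(\bigoplus\mathrm{pr}_i^*L)$ that it generates. After ordering the points of the principal component, $\mathcal{E}_d$ maps onto $L^{[d]}$, and we get a birational morphism from $\mathbb{P}(L^{[d]})$ to $\operatorname{Proj}\mathcal{A}_d$. Therefore
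\begin{equation}\label{eq:hilb}
 \sum_k\chi(X^d,\mathcal{A}_{d,k})\,e^{-km}=d!\,N_d\,m^{-4d}+O(m^{1-4d}).
\end{equation}

Make the same construction for $\A^3$, giving the coordinates weights $t_1,t_2,t_3$ and the generator of $L$ weight $q^2$. Define $V(\ep;m)$ to be the limit of the exponential generating series of the characters of the $\mathcal{A}_d$. Its $d$-th coefficient is the equivariant multiplicity of the $4d$-dimensional variety
\[
 \Sigma_d=\overline{\Big\{\Big(\sum[P_i],\ \sum a_i\,\mathrm{ev}_{P_i}\Big)\Big\}}
 \subseteq\Sym^d\A^3\times\C[x_1,x_2,x_3]_{\leq2d}^*.
\]
We write $e_1,e_2,e_3$ for the elementary symmetric functions of $\ep_1,\ep_2,\ep_3$.

\begin{prop}\label{prop:local}
One has $\log V=P(\ep;m)/e_3$, where the coefficient of $z^d$ in $P$ is symmetric in the $\ep_i$, homogeneous of degree $3-4d$, and regular at $\ep=0$. If $\gamma_1,\gamma_2,\gamma_3$ are the Chern roots of $T_X$ and $x=z/m^4$, then
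\[
 \sum N_dx^d=\exp\int_XP(\gamma;m-L).
\]
\end{prop}

\pf Apply Lemma \ref{lem:cum} to the inclusions among the algebras $\boxtimes_{B\in\pi}\mathcal{A}_{|B|}$. For $\A^3$ we obtain a graded module supported on the small diagonal. Its character is $g_d(t,q^2)/\prod_{i\leq3}(1-t_i)$, where $g_d$ has only denominators $1-q^2t^a$. This proves the first assertion.

The construction commutes with local isomorphisms of $(X,L)$. So in each degree the homology, pushed forward to $X$, is associated to a representation of a group of jets. This group is an extension of $GL_3\times\C^*$ by a unipotent group, so the Chern character is $g_d(e^{-\gamma},q^2e^L)$. The second assertion now follows from Riemann--Roch and (\ref{eq:hilb}), by comparing the coefficients of $m^{-4d}$. \done

We need $P$ only modulo terms of degree $4$ in $\ep$. With $\eta=-e_1$ and $b=m+\eta$, we write it as
\begin{equation}\label{eq:P}
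 P\equiv\sum_{j=0}^3\eta^jF_j(b)+e_2\big(U_0(b)+\eta U_1(b)\big)+(e_3-e_1e_2)\,\Psi(b).
\end{equation}
It remains to find these seven series.

\section{Complexes from the Jacobi identity}\label{sec:complex}

Given pairs of functions $(a_i;b_i)$ with $\sum a_ib_i=0$, take the Koszul complex of the $a_i$, with generators $\xi_i$, and add multiplication by $\sum b_i\xi_i$ to its differential. The result is a $\mathbb{Z}/2$-graded complex whose homology is killed by all $a_i$ and $b_i$. If $a_i$ is a coordinate function, we may delete that pair and set $a_i=0$ without changing the homology. Exchanging $a_i$ with $b_i$ reverses the parity and twists the complex by a character.

Let $M=\C^d$ with its standard quadratic form, and let $A_1,\dots,A_4$ be generic symmetric matrices. Their entries have weights $t_1,\dots,t_4$ for the torus $T=\{t_1t_2t_3t_4=1\}$; thus $\ep_4=\eta$. Pairing the Jacobi identity for $A_1,A_2,A_3$ with $A_4$ gives
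\[
 \Tr\big([A_1,A_4][A_2,A_3]+[A_2,A_4][A_3,A_1]+[A_3,A_4][A_1,A_2]\big)=0.
\]
Let $v,v'\in M$ be generic vectors, of weights $q$ and $q'=t_1t_2/q$. We define three $O(d)$-equivariant complexes.
\begin{itemize}
\item $\cC_d$ has the pairs $([A_1,A_4];[A_2,A_3])$, $([A_2,A_4];[A_3,A_1])$, $([A_3,A_4];[A_1,A_2])$.
\item $\cK_d$ has in addition the pair $(A_4v;0)$.
\item $\cI_d$ is obtained from $\cC_d$ by adding $vv'^{\,T}-v'v^T$ to $[A_1,A_2]$, and adjoining the pairs $(A_4v;-2A_3v')$ and $(A_4v';2A_3v)$.
\end{itemize}
For such a complex $\mathcal{X}$, let $\langle\mathcal{X}\rangle$ be the character of $(\mathrm{H}(\mathcal{X})\otimes\det M)^{O(d)}$. The description of the closed orbits below shows that it is defined. Let
\[
 Z_{\mathrm{N}}(y)=\sum_d(-z)^d\int_{M(2,d)}1=1+\frac{2z}{\ep_1\ep_2(y^2-(\ep_1+\ep_2)^2)}+\cdots
\]
be Nekrasov's partition function \cite{NY1}. Here $M(2,d)$ is the moduli space of framed sheaves of rank two on $\mathbb{P}^2$, and the framing weights are $\pm y/2$.

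\begin{prop}\label{prop:limits}
The series $\sum\langle\cC_d\rangle z^d$, $\sum\langle\cK_d\rangle z^d$ and $\sum\langle\cI_d\rangle z^d$ have the limits $1$, $V(\ep;m)$ and $Z_{\mathrm{N}}(m-\ep_1-\ep_2)$, respectively.
\end{prop}

\pf At a point of the support, let $M'\subseteq M$ be the submodule generated by the vectors ($M'=0$ for $\cC_d$). Any isotropic submodule $N\subseteq M'^\perp$ lets us degenerate the point to the associated graded of $N\subseteq N^\perp\subseteq M$. So on a closed orbit $M=M'\perp M''$, where $M''$ is an orthogonal sum of common eigenlines. Put $d'=\dim M'$. The summand $M''$ is described by a point of $\Sym^{d-d'}\A^4$.

For $\cK_d$, the summand $M'$ is a Gorenstein quotient of $\C[x_1,x_2,x_3]$ together with the functional $g\mapsto v^Tg(A)v$. Finite Gorenstein subschemes of $\A^3$ are smoothable \cite{Kle,KMR}, so these data form an irreducible family of dimension $4d'$. For $\cI_d$, the summand $M'$ is the ADHM datum of a framed vector bundle of rank two \cite{Don}, and the same holds. Thus the quotient of the support is a union of irreducible strata of dimension $4d$, indexed by $d'$. We find the generic length on each.

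Suppose that $d'<d$. At a general point $A_4$ has a simple nonzero eigenvalue on a line in $M''$. Put $A_4$ in block diagonal form near this point. The variables that are odd for the reflection in the line are then all eliminated by entries of $[A_i,A_4]$, $A_4v$ and $A_4v'$. So the reflection acts trivially on the homology. It acts by $-1$ on $\det M$, and the generic length is $0$.

Suppose that $d'=d$. The first members of the pairs are linear in $A_4$, and they vanish only if $A_4=0$. Eliminating $A_4$ leaves the dual Koszul complex of a section of a bundle, of rank $d^2-d$ for $\cK_d$ and $d^2$ for $\cI_d$. For $\cK_d$ its zero scheme consists of commuting triples, and is smooth of codimension $d^2-d$ where $A_1$ has distinct eigenvalues. For $\cI_d$ it is given by $A_3=0$ and the ADHM equation, and is smooth of codimension $d^2$. So the generic length is $1$ for $\cK_d$ and $(-1)^d$ for $\cI_d$. The closure of the stratum is finite and birational over $\Sigma_d$ in the first case, and over the Uhlenbeck space in the second. \done

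For a series $f$ in auxiliary variables with no constant term, write
\[
 S(fM)=\exp\sum_k\frac{p_k(f)\,\psi^k(M)}{k},\qquad
 Z[f]=\sum_d\langle\cC_d\otimes S(fM)\rangle z^d .
\]
Here $\psi^k$ is the Adams operation, and $p_k$ raises all variables, including the $t_i$, to the $k$-th power. Grading $\cK_d$ by the degree in $v$, we see that
\begin{equation}\label{eq:K}
 Z[q(1-t_4)]\ \text{ is the expansion of }\ \sum\langle\cK_d\rangle z^d\ \text{ at }q=0.
\end{equation}

\begin{lem}\label{lem:linear}
The series $\log Z[0]$ has at most a simple pole along $t_4=1$. The series $\log(Z[(1-t_4)f]/Z[0])$ is regular there, and its restriction to $t_4=1$ is additive in $f$.
\end{lem}

\pf Write $\log Z[f]=\sum_\mu c_\mu p_\mu(f)$, where $\mu$ runs over integer partitions. Since $p_\mu((1-t_4)f)$ is divisible by $(1-t_4)^{\ell(\mu)}$, it suffices to show that each $c_\mu$ has at most a simple pole. We may assume for this that $f$ is a sum of variables.

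For a set partition $\pi$, take the tensor product of the complexes $\cC_{|B|}\otimes S(fM)\otimes\det M$ over the blocks. Take the invariants in its homology, and adjoin the ordered eigenvalues of $A_4$. Call the result $N_\pi$. Restriction to block diagonal matrices defines maps $N_\pi\to N_{\pi'}$. Where two groups of eigenvalues are disjoint, $A_4$ can be made block diagonal, and the off-diagonal entries of $[A_i,A_4]$ eliminate those of $A_i$. So Lemma \ref{lem:cum} applies with $Y=\A^1$.

It follows that the claim holds once the coefficient of $z^d$ in $Z[f]$ is multiplied by $\prod_{j\leq d}\frac{1-t_4^j}{j(1-t_4)}$. With $t_4=e^{-\hbar}$, this factor is $\exp(T(\hbar d)/\hbar)$ for a power series $T$ over $\Q[[\hbar]]$. Lemma \ref{lem:wkb} removes it. \done

\section{The MacMahon factor}\label{sec:mac}

\begin{prop}\label{prop:mac}
With $x=z/b^4$, one has $\Psi=\frac12\log\mathsf{M}\big(x^2\exp(8F_0''')\big)$.
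\end{prop}

\pf We expand $\langle\cK_d\rangle$ at $q=\infty$. In the space of all $(A_i,v)$, let $\mathcal{U}_n$ be the locus where the submodule $N$ generated by $v$ is isotropic of dimension $n$. On the complement of the $\mathcal{U}_n$, finitely many invariants $v^Tg(A)v$ have no common zero, so their Koszul complex is exact. Hence the two-sided series in $q$ that records the cohomology of this open set is killed by a nonzero polynomial in $q$. We shall see that the local cohomology along $\mathcal{U}_n$ gives a series in $q^{-1}$. So the expansion at $\infty$ is the sum of these local cohomology characters.

The stratum $\mathcal{U}_n$ is smooth. It is induced from the stabilizer of $N$, and retracts onto the locus where the matrices are block diagonal for $M=N\oplus M''\oplus N^*$. Filter the local cohomology by the order of the pole, and then by the weights of the center of $GL(N)$. The graded pieces live on the block diagonal locus, and only finitely many contribute to each power of $q^{-1}$. There $\cK_d$ restricts to the tensor product of $\cC_{d-2n}$, a complex $\mathcal{D}_n$ on the space of matrices on $N$ with a cyclic vector, and an exterior algebra with zero differential.

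Eliminate $A_4$ from $\mathcal{D}_n$, as in Proposition \ref{prop:limits}. What remains is $(\Lambda(t_4\Omega^1),dw\wedge{})$ on the variety of triples of matrices with a cyclic vector modulo $GL(N)$, where $w=\Tr A_1[A_2,A_3]$. The critical scheme of $w$ is $\Hilb^n(\A^3)$. The fixed points of the subtorus $t_4=1$ on it are the monomial ideals, and they are reduced points of the fixed scheme \cite{BF}. So the local character of $\mathcal{D}_n$ at such a point is regular along $t_4=1$, and there it equals $(-1)^r$, where $r$ is the dimension of the ambient fixed locus. The Hessian of $w$ pairs the weight $t_4^j$ perfectly with $t_4^{-1-j}$ on this locus. So $r$ is even, and the value is $1$.

Let $\mathcal{O}$ be the order ideal of a monomial ideal, and put $x_a=q^{-1}t^{-a}$ for $a\in\mathcal{O}$. The weights of $M$ are the $x_a^{\pm1}$ and the weights $s$ of $M''$. Put
\[
 J(\xi)=\frac{(1-\xi)\prod_{i\leq3}(1-t_it_4\xi)}{\prod_{i\leq4}(1-t_i\xi)},\qquad
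 \tilde J(\xi)=J(\xi)J(\xi^{-1})=t_4^2\,S\Big(-\xi\prod_{i\leq4}(1-t_i)\Big).
\]
The off-diagonal variables, generators and group directions contribute the expansion at $q=\infty$ of
\[
 \prod_s\frac{1-t_4qs}{1-qs}\ \prod_{a,s}\tilde J(x_as)\ \prod_{a<a'}\tilde J(x_ax_{a'})\
 \prod_a\frac{1-t_4q/x_a}{(1-q/x_a)\prod_{i\leq4}(1-t_ix_a^2)(1-t_ix_a^{-2})}.
\]
Summed over $d$, the first two products give $Z[f]$ evaluated at $zt_4^{2n+1}$, where $f=q^{-1}(1-t_4^{-1})-\sum_ax_a\prod_{i\leq4}(1-t_i)$.

Now divide by $Z[0]$, set $t_4=1$, apply Lemma \ref{lem:linear}, and take the limit. The factors $Z[0](zt_4^{2n+1})/Z[0](z)$ tend to $1$ by Proposition \ref{prop:limits}. We obtain, for $e_1=0$ and $m_a=m+2a\cdot\ep$,
\[
 V(m)V(-m)=\sum_{\mathcal{O}}\prod_{a\in\mathcal{O}}
 \frac{z^2}{m_a^2\prod_{i\leq3}(m_a^2-\ep_i^2)}
 \prod_{I\subseteq\{1,2,3\}}V\Big(-m_a+2\sum_{i\in I}\ep_i\Big)^{-(-1)^{|I|}}.
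\]
Finally let $\ep\to0$. By homogeneity $P(\ep;-m)=-P(-\ep;m)$, so the left side tends to $e^{2\Psi}$. The factor for each $a$ tends to $x^2\exp(8F_0''')$, and $\mathsf{M}$ counts the order ideals in three variables. \done

\section{A trace syzygy}\label{sec:trace}

From now on we restrict to the subtorus $T'=\{t_1t_4=t_2t_3=1\}$. On it $e_3=e_1e_2$, so it detects all the series in (\ref{eq:P}) except $\Psi$.

\begin{prop}\label{prop:flip}
On $T'$, the series $Z[f+q(1-t_3)(1-t_4)]$ is the expansion at $q=0$ of $\sum I_d(q)z^d$, where $I_d(q)=t_4^{-d}\langle\cI_d\otimes S(fM)\rangle$.
\end{prop}

\pf Let $k=\Q(t_1,t_2,q)$ and $R=k[s_1^{\pm1},\dots,s_d^{\pm1}]$. The ring $R^{S_d}$ acts, through tensor products with representations of $GL_d$, on the equivariant Grothendieck groups of the supports of $\cC_d$ and $\cI_d$, tensored with $k$. We claim that the classes $[\cC_d]$ and $[\cI_d]$ are killed by an ideal $\mathfrak{a}$ of finite codimension, defined over $\Q(t_1,t_2)$.

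Let the quadratic form vary, so that $GL_d$ acts, and restrict to the diagonal torus. This is injective on Grothendieck groups. Let $\mathfrak{p}$ be a prime of $R$ modulo which some $s_i^2$ is not a monomial in $t$. It suffices to show that the classes vanish at $\mathfrak{p}$. By Thomason's concentration theorem \cite{Tho}, we may restrict to the locus fixed by the subgroup on which all characters congruent to $1$ modulo $\mathfrak{p}$ are trivial.

Let $e$ be the projection to the coordinates $j$ for which $s_j/s_i$ is congruent to a monomial in $t$. On the fixed locus $e$ commutes with every $A_l$ and has isotropic image. So $e-e^*$ is an invariant skew endomorphism of nonzero norm, and we have the trace syzygies
\[
 \Tr\big((e-e^*)[A_1,A_4]\big)=\Tr\big((e-e^*)[A_2,A_3]\big)=0.
\]
The restricted complex therefore has a pair $(0;0)$, whose generator has weight $t_1t_4=1$. Its class is zero, which proves the claim.

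Restriction of $\cI_d$ to $v=v'=0$ gives
\[
 \prod_i(1-qs_i)(1-q's_i)\cdot[\cI_d]=\prod_i(1-qt_4s_i)(1-q't_4s_i)\cdot[\cC_d].
\]
The product on the left is invertible modulo $\mathfrak{a}$, and its inverse can be computed by expanding at $q=0$. Since $1/q'=qt_3t_4$ and $M\cong M^*$, the ratio of the two products expands to $t_4^d\,S(q(1-t_3)(1-t_4)M)$. \done

\section{A recursion}\label{sec:rec}

We adjoin square roots of $t_1$ and $t_2$. For $r,s\geq1$ put
\[
 q_0=t_1^{(1+r)/2}t_2^{(1+s)/2},\qquad q_1=q_0t_2^{-s},\qquad
 M_0=\sum_{0\leq i<r,\ 0\leq j<s}t_1^{\,i-(r-1)/2}\,t_2^{\,j-(s-1)/2}.
\]

\begin{lem}\label{lem:res}
The function $I_d$ is invariant under $q\mapsto q'$. Up to this symmetry, its only poles are simple poles at the points $\pm q_0$ with $rs\leq d$. The residue at $\pm q_0$ is
\[
 c\,w^d\,S(\pm fM_0)\,I_{d-rs}(\pm q_1),
\]
where the sign multiplies each weight of $M_0$, $w$ is a monomial in $t^{1/2}$, and $c$ and $w$ do not depend on $d$ or $f$.
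\end{lem}

\pf The symmetry is induced by $(v,v')\mapsto(v',-v)$. The action of $-1\in O(d)$ reduces us to the sign $+$. The weights of the invariants show that a pole lies on a subtorus $T''=\{q=q_0\}$ with $r,s\in\mathbb{Z}$. This subtorus must fix a closed orbit other than $0$.

On such an orbit the matrices vanish on $M''$, and $M'$ has a self-dual bigrading. In it $A_1,A_2$ have degrees $(1,0),(0,1)$, and $v,v'$ have degrees $\frac12(1+r,1+s)$, $\frac12(1-r,1-s)$. The vectors generate $M'$, on which the form is nondegenerate. So $v\neq0$ forces $r,s\leq-1$, and $v'\neq0$ forces $r,s\geq1$. By symmetry we take the second case. Then $v=0$, and $M'$ is a bigraded Gorenstein algebra, namely $\C[x_1,x_2]/(x_1^r,x_2^s)$. Its character is $M_0$. The only parameter is the invariant $\phi=v'^{\,T}A_1^{r-1}A_2^{s-1}v'$.

It follows that the pole is simple. Up to a constant, the residue is the $T''$-character of the restriction of the complex to $\phi=0$. The fixed locus is finite over the $\phi$-line, so this equals the local character at the fixed point with $\phi=1$. We compute it on a Luna slice, with stabilizer $O(M'')$. Let $B=M'\oplus M'\oplus\C^2$. The ADHM complex $M'\to B\to M'$ is exact at the ends, and its middle cohomology $E$ is a symplectic plane with weights $q_1$ and $t_1t_2/q_1$. The linear terms of the pairs eliminate variables as follows.
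\begin{itemize}
\item In the $M'$ block all pairs disappear, as in Proposition \ref{prop:limits}. A smooth factor remains, independent of $d$.
\item The off-diagonal parts of $(A_1,A_2,v,v')$ form $B\otimes M''$. Passing to the slice and imposing the off-diagonal ADHM equation leaves an element $\mathsf{v}\in E\otimes M''$.
\item For $i=3,4$, the off-diagonal parts of $([A_1,A_i],[A_2,A_i],A_iv,A_iv')$ form two copies of $B\otimes M''$, paired with each other. They eliminate the off-diagonal parts of $A_3$ and $A_4$, and leave the pair $(A_4\mathsf{v};A_3\mathsf{v})$.
\end{itemize}
Rescale the surviving variables with weight $1$ and the eliminated ones with weight $2$, and pass to the initial forms. The complex becomes $\cI_{d-rs}$, with $E$ in place of $\C^2$, times the smooth factor. The fixed point is still isolated, so the local character is unchanged.

The second and third eliminations each require exchanging $rs$ copies of $M''$ between first and second members of pairs. The total number is even, so no sign or power of $\det M''$ arises, and the twist is a monomial raised to the power $\dim M''$. Finally, $S(fM)=S(fM_0)S(fM'')$. \done

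Put $y_{r,s}=r\ep_1+s\ep_2$, and let $\square_{rs}$ be the set of the $rs$ linear forms $(2i-r+1)\ep_1+(2j-s+1)\ep_2$, with $0\leq i<r$ and $0\leq j<s$. Put
\[
 W(y)=\tfrac12\log\frac{(b+\eta)^2-y^2}{(b-\eta)^2-y^2}.
\]

\begin{prop}\label{prop:rec}
There are $R_{rs}\in\Q(\ep_1,\ep_2)$ with the following property. Define $\cZ(y;b)$, for independent variables $b$ and $\eta$, by
\begin{equation}\label{eq:rec}
 \cZ(y;b)=1+\sum_{r,s\geq1}\frac{z^{rs}R_{rs}}{y^2-y_{r,s}^2}\,
 \exp\Big(\sum_{\xi\in\square_{rs}}W(\xi)\Big)\,\cZ(y_{r,-s};b).
\end{equation}
Then $\cZ=Z_{\mathrm{N}}$ for $\eta=0$. For $(\ep_1,\ep_2,\ep_3)=(-\eta,\ep,-\ep)$, one has
\begin{equation}\label{eq:adj}
 V(y-\eta+\ep)=V(y-\eta-\ep)\,\cZ(y;y-\ep).
\end{equation}
\end{prop}

\pf The function $I_d$ is rational in $q+q'$. By Proposition \ref{prop:flip}, its value at $q=0$ is the coefficient of $z^d$ in $Z[f]$. So Lemma \ref{lem:res} gives its partial fraction decomposition. For $f=0$ the limit is $Z_{\mathrm{N}}$, with $y=m-\ep_1-\ep_2$, and this defines the $R_{rs}$.

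Next take $f=\varrho(1-t_4)$, with $\varrho=e^{-\lambda(b-\eta)/2}$. Then $Z[f]$ has the limit $V(b-\eta)$ by (\ref{eq:K}), and $S(fM_0)$ tends to the exponential in (\ref{eq:rec}). By induction on $d$, the decomposition shows that $I_d$ is rational in $(q,\varrho)$, and that $\lambda^{4d}I_d$ has limits near $q=1$ and near $q=-1$. In each case the poles of the opposite sign contribute $O(\lambda^2)$. The limit near $q=1$, divided by $V(b-\eta)$, therefore satisfies (\ref{eq:rec}).

No factor of a denominator involves both $q$ and $\varrho$, so we may put $\varrho=qt_3$. Then $f+q(1-t_3)(1-t_4)=q(1-t_4)$, which gives (\ref{eq:adj}). \done

\section{Solution of the recursion}\label{sec:SW}

We first fix notation for modular forms. Put $\tau=\log(-p)$, $D=d/d\tau$, and
\[
 \omega^4=-p\,\vartheta^8,\qquad\varphi=4\omega^4,\qquad\alpha=2D\log\Theta_0,\qquad
 \beta=\frac14+6\sum_{n\geq1}\frac{np^n}{1+p^n}.
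\]
The classical identities for theta functions and Eisenstein series of level two read
\begin{equation}\label{eq:ode}
\begin{gathered}
 D\alpha=\alpha^2+\varphi,\qquad D\beta=2\alpha\beta-2\varphi,\qquad D\varphi=G\varphi,\qquad G=4(\alpha+\beta),\\
 \Theta_0^8=16(\beta^2+\varphi),\qquad D\log\Theta_2=\varphi/2,\qquad D\log\Theta_4=2\beta\varphi.
\end{gathered}
\end{equation}
Put $u=4\beta/\omega^2$ and $\Delta=u^2+64=\Theta_0^8/\omega^4$. Then $Du=-\Delta\omega^2/2$ and $D\log\Delta=-4\beta$, and $\omega$ is killed by $\mathcal{L}=\partial_u\Delta\partial_u+\frac14$. Finally put
\[
 \psi_0=-4z^{1/4}/\omega,\qquad y_0=D\psi_0=z^{1/4}G/\omega,\qquad h=Dy_0=-z^{1/4}\Delta\omega^3/4.
\]
The equation $y=y_0(\tau)$ says that $z/y^4=-p\,\vartheta^8/G^4$. We use it to regard modular forms as series in $z/y^4$. A prime on a function of $y$ denotes $d/dy=h^{-1}D$.

We use the following theorem of Nakajima and Yoshioka (\cite{NY1}, \cite[\S7]{NY2}; see \cite{GNY} for the formulas in rank two), with $\Lambda^4=-z$ and $a=y/2$ in their notation. One has
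\[
 \ep_1\ep_2\log Z_{\mathrm{N}}=\Phi_0+(\ep_1^2+\ep_2^2)\,\Omega_0+\ep_1\ep_2\,\Omega_0^*+O(\ep^4),
\]
and the function $\Pi_0=\frac12y^2(\log(z/y^4)+6)-2\Phi_0$ satisfies
\begin{equation}\label{eq:NY}
 \Pi_0''=\tau,\qquad2z\partial_z\Pi_0=\sqrt z\,u,\qquad
 \Omega_0=\tfrac1{24}\log\frac{z\Delta}{y^4}=\tfrac13\log\Theta_0-\tfrac16\log G.
\end{equation}
It follows that $y\tau-\Pi_0'=\psi_0$.

Let $g(y)$ be the even function with $g''=W$ and $g(0)=0$. We expand functions of $y$ and $b$ in powers of $1/b$. A series is \textbf{polynomial in} $\bv$ if it lies in $\Q[\bv][[z,\eta,1/b]]$.

\begin{prop}\label{prop:SW}
One has $\ep_1\ep_2\log\cZ=\Phi+(\ep_1^2+\ep_2^2)\Omega+\ep_1\ep_2\Omega^*+O(\ep^4)$. Put
\[
 \Pi=\tfrac12y^2(\log(z/y^4)+6)+g-2\Phi,\qquad\tau=\Pi'',\qquad\psi=y\tau-\Pi',\qquad\bv=\sqrt z\,u(\tau).
\]
Then the following series are polynomial in $\bv$:
\[
 z^{-1/4}\omega(\tau)\,\psi,\qquad\partial_b\Pi,\qquad
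 \Omega-\tfrac1{24}\log\frac{z\Delta(\tau)}{y^4}+\frac W{12}.
\]
\end{prop}

\pf The recursion (\ref{eq:rec}) says that $\cZ$ is even, tends to $1$ at $y=\infty$, and has simple poles whose residues satisfy certain linear conditions. Put $\hbar=\ep_1\ep_2$. Since $y_{r,s}^2-y_{r,-s}^2=4rs\hbar$, the operator $y^2/4-\hbar z\partial_z$ preserves the conditions for $W=0$. Let $\hat g$ be an even solution of
\[
 \hat g(y+\ep_1+\ep_2)+\hat g(y-\ep_1-\ep_2)-\hat g(y+\ep_1-\ep_2)-\hat g(y-\ep_1+\ep_2)=2W(y),
\]
chosen so that $\hbar\hat g=\frac12g-\frac1{12}(\ep_1^2+\ep_2^2)W+O(\ep^4)$. The sum of $W$ over $\square_{rs}$ telescopes to $\hat g(y_{r,s})-\hat g(y_{r,-s})$. Hence
\[
 e^{\hat g}\exp\big(T(y^2/4-\hbar z\partial_z)/\hbar\big)\,Z_{\mathrm{N}}
\]
satisfies the conditions for $W$, for any series $T$ with polynomial coefficients. We allow $T$ to depend on $z$, treating this $z$ as a constant during the differentiation. By Lemma \ref{lem:wkb}, $\hbar$ times the logarithm of this expression is regular in $\ep$. Its polynomial part at $y=\infty$ is $\hbar\hat g+T(y^2/4)$ plus terms of higher order in $z$. So we can solve order by order for a $T$, regular in $\ep$, that makes the polynomial part vanish. The expression then equals $\cZ$. Its expansion has the stated form because $\cZ$ is symmetric and even in $(\ep_1,\ep_2)$.

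Solving the Hamilton--Jacobi equation of Lemma \ref{lem:wkb}, we find that $\Pi$ is the critical value in $(\ell,\bu)$ of
\[
 \Pi_0(y,ze^\ell)-\tfrac12\ell\bu+T_0(\bu),
\]
and that $\Omega=\Omega_0(y,ze^\ell)-W/12+T_2(\bu)$ at the critical point. Here $T_0$ and $T_2$ are polynomial in $\bu$. So $\ell=2\,dT_0/d\bu$ and $\partial_b\Pi=\partial_bT_0$ are polynomial in $\bu$, or equivalently in $\bw=e^{-\ell/2}\bu$. Also $\Omega+W/12-\frac1{24}\log(\hat\Delta/y^4)$ is polynomial in $\bw$, where $\hat\Delta=\bw^2+64z$.

It remains to pass from $\bw$ to $\bv$. Regard $\sigma_0=(y_0,\Pi_0')$ as a function of $\sqrt z\,u$, and denote derivatives in this variable by dots. Then
\[
 \dot\sigma_0=\tfrac12z^{-1/4}\omega\cdot(1,\tau),\qquad4\hat\Delta\ddot\sigma_0+\sigma_0=0,\qquad\det(\sigma_0,\dot\sigma_0)=-2.
\]
By homogeneity, $\sigma=(y,\Pi')$ equals $e^{\ell/4}\sigma_0(\bw)$. So $\dot\sigma$ is proportional to $\dot\sigma_0+\dot\ell\sigma_0/4$. The differential equation shows that $\hat\Delta^n\sigma_0^{(n+1)}$ is a combination of $\sigma_0$ and $\dot\sigma_0$ with polynomial coefficients. By Taylor's formula, the same is true of
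\[
 \dot\sigma_0(\bw+\hat\Delta k)=\dot\sigma_0-\tfrac14k\sigma_0+O(k^2).
\]
So there is a unique small $k$, polynomial in $\bw$, that makes this vector proportional to $\dot\sigma$. The slope of $\dot\sigma$ is $\Pi''$; hence $\bv=\bw+\hat\Delta k$. Thus $\bv$ and $\bw$ are polynomial in each other, and $(\bv^2+64z)/\hat\Delta=1+2\bw k+\hat\Delta k^2$. Finally, $z^{-1/4}\omega\psi=2\det(\sigma,\dot\sigma_0(\bv))$ is a polynomial multiple of the constant Wronskian. \done

\section{Expansion on the diagonal}\label{sec:calc}

Equation (\ref{eq:adj}) requires $\Phi$ and $\Omega$ at $y=b$. This makes sense because, by (\ref{eq:rec}), their coefficients at each order in $z$ and $\eta$ are Laurent polynomials in $y$ and $b$. We have
\[
 W=\eta W_1+\tfrac16\eta^3\partial_b^2W_1+O(\eta^5),\qquad W_1=\frac1{b+y}+\frac1{b-y}.
\]
Proposition \ref{prop:SW} holds equally with $\eta W_1$ in place of $W$, and we make this replacement in the present section. Write $\sum\eta^j\Phi_j(y,b)$ and $\sum\eta^j\Omega_j(y,b)$ for the resulting series. The original $\Phi$ is then $\sum\eta^j\Phi_j+\frac16\eta^3\partial_b^2\Phi_1$ modulo $\eta^4$. A bar denotes restriction to $y=b$, and modular forms are evaluated at the point $\tau_b$ where $y_0=b$.

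\begin{prop}\label{prop:diag}
One has
\[
 \bar\Phi_1'=-6\Omega_0,\qquad\bar\Phi_2=2\log\Theta_2,\qquad\bar\Phi_3=-\tfrac13(\log\Theta_4)',
\]
\[
 \overline{\partial_b^2\Phi_1}=\tfrac14(\log G)',\qquad
 \bar\Omega_1=-\big(\tfrac23\log\Theta_2+\tfrac1{24}\log G\big)'.
\]
\end{prop}

\pf All these series vanish at $z=0$, so we may ignore terms independent of $z$.

\emph{Step 1: two kernels.} Write $u_*=u(\tau_*)$ and $\omega_*=\omega(\tau_*)$, and put
\[
 \Gamma(\tau,\tau_*)=\frac1{\omega}\int_\infty^{u_*}\frac{\omega(s)\,ds}{s-u}=\log(\tau-\tau_*)+\gamma(\tau,\tau_*),\qquad
 \Xi(\tau,\tau_*)=\log\frac{\sqrt z\,(u-u_*)}{\tau-\tau_*}.
\]
Both $\gamma$ and $\Xi$ are regular on the diagonal. Put $h_j=D^jh/h$ and $u_j=D^{j+1}u/((j+1)!\,Du)$. Since $h$ is proportional to $\omega Du$, for $\tau_*=\tau+\delta$ we have
\[
 k(\tau,\tau_*):=\partial_{\tau_*}\Gamma=\frac{\sum h_j\delta^j/j!}{\delta\sum u_j\delta^j}=:\frac1\delta+\sum_{j\geq0}k_j(\tau)\,\delta^j.
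\]
The operator $\mathcal{L}$ has the same effect on $1/(s-u)$ in either variable, and $D^2(F/\omega)=\frac14\Delta\omega^3\mathcal{L}F$ for every $F$. Integration by parts therefore gives $\partial_\tau^2\Gamma(\tau,\tau_*)=-\partial_{\tau_*}k(\tau_*,\tau)$. In particular, $\partial_\tau\gamma$ is constant along the diagonal. The constant is $0$, since $\Gamma$ tends to $\log\tanh((\tau-\tau_*)/8)$ as $p\to0$. Hence
\begin{equation}\label{eq:gamma}
 \partial_\tau\gamma=\sum_{j\geq0}g_j(\tau_*)\frac{(\tau-\tau_*)^{j+1}}{j+1},\qquad g_j=(j+1)k_{j+1}-Dk_j.
\end{equation}

\emph{Step 2: the global form of the solution.} Near $y=b$, the functions $\Pi'+\eta\log(y-b)$, $\partial_b\Pi-\eta\log(y-b)$ and $\tau+\eta/(y-b)$ are regular. Regard $\psi$ and $\partial_b\Pi$ as functions of $\tau$. Their singular parts at $\tau_b$ are then $\rho\log(\tau-\tau_*)$ and $\varsigma\log(\tau-\tau_*)$. Here $\rho$ and $\varsigma$ are linear functionals in the variable $\tau_*$, with $\rho(1)=\varsigma(1)=\eta$, given at each order in $\eta$ by finitely many derivatives at $\tau_b$. We claim that
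\begin{equation}\label{eq:global}
 \psi=\psi_0+\rho\,\Gamma,\qquad\partial_b\Pi=\varsigma\log\big(\sqrt z\,(u-u_*)\big).
\end{equation}
Multiply the first equation by $z^{-1/4}\omega$, and consider the difference of the two sides of either equation at a fixed order in $z$ and $\eta$. It is a function of $\bv$ whose only possible singularities are at $0$ and $b^2$. It is regular at $0$ by Proposition \ref{prop:SW}, and at $b^2$ by construction. At infinity it tends to $0$ for the first equation, and to a constant independent of $z$ for the second. Liouville's theorem proves (\ref{eq:global}).

\emph{Step 3: first order.} To first order, $\rho$ and $\varsigma$ are $\eta$ times evaluation at $\tau_b$. So, with $\bv$ taken at $\eta=0$,
\[
 \partial_b\Phi_1=-\tfrac12\log\frac{\bv(y)-\bv(b)}{y^2-b^2}.
\]
This is symmetric in $y$ and $b$, and equals $\frac12\log G$ on the diagonal, since $\bv'=2y/G$. The formula for $\overline{\partial_b^2\Phi_1}$ follows.

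Since $y=d\psi/d\tau$, the first-order variation of $\tau$ at fixed $y$ is $-\partial_\tau\Gamma/h$. Proposition \ref{prop:SW} and Liouville's theorem give
\[
 \Omega_1=\frac{\beta}{6h}\,\partial_\tau\Gamma(\tau,\tau_b)-\frac{W_1}{12}
 -\Big(\frac{\beta(\tau_b)}6+\frac1{12}\Big)\frac{\bv'(b)}{\bv(y)-\bv(b)},
\]
where the last term cancels the pole at $y=b$. By (\ref{eq:gamma}) and $h_1=3\alpha-\beta$, the value at $y=b$ is
\[
 \frac{D\beta-\frac12\beta h_1-\frac12\beta(\alpha+\beta)}{6h}-\frac{\alpha+\beta}{24h}-\frac1{24b}
 =-\frac{\varphi}{3h}-\frac{(\log G)'}{24}.
\]
This is the formula for $\bar\Omega_1$.

\emph{Step 4: a local coordinate.} Up to a term independent of $z$, the value $\mathcal{S}$ of $\Pi'+\partial_b\Pi$ at $y=b$ is $\Pi_0'(b)-2\sum_{j\geq1}\eta^j\bar\Phi_j'$. To compute it, choose a coordinate $\zeta$ that vanishes at $y=b$, and constants $c$ and $\kappa=O(\eta)$, such that
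\[
 \tau=c+\zeta+\kappa/\zeta.
\]
This can be solved uniquely, order by order in $\eta$. Expand a regular function of $\tau$ as $F=F_{[0]}+\sum_{j\geq1}F_{[j]}(\zeta^j+\kappa^j\zeta^{-j})$. Both $\rho\log(\tau-\tau_*)$ and $\varsigma\log(\tau-\tau_*)$ equal $\eta\log\zeta$ plus negative powers of $\zeta$.

Put $Y=y_0+\rho\,\partial_\tau\gamma$, so that $y=Y+\rho((\tau-\tau_*)^{-1})$. The negative powers of $\zeta$ must cancel in $y$ and in $\partial_b\Pi$. This gives $b=Y_{[0]}$ and $\eta=-\kappa Y_{[1]}$. Taking residues, it also gives
\[
 \rho F=-\sum_{j\geq1}\kappa^jY_{[j]}\big(F_{[j-1]}-\kappa F_{[j+1]}\big),\qquad
 \varsigma F=\eta F_{[0]}+\sum_{j\geq1}j\kappa^j(\varsigma\Xi)_{[j]}F_{[j]}.
\]
The constant term of $y\tau-\psi+\partial_b\Pi$ is
\[
 \mathcal{S}=cb-\eta-(\psi_0+\rho\gamma)_{[0]}+(\varsigma\Xi)_{[0]}.
\]

\emph{Step 5: third order.} We expand these equations in $\kappa$, evaluating all coefficients at $\tau=c$. They give
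\[
 \eta=-\kappa h(1+\kappa w_1+\cdots),\qquad b=y_0(c)+hB,\qquad B=\kappa h_1+\kappa^2B_2+\cdots.
\]
Modulo $\kappa^3$, the first four moments of $\rho/\eta$ about $c$ are $\frac12\kappa h_1+\kappa^2m_2$, $\kappa+\frac16\kappa^2h_2$, $\kappa^2h_1$ and $2\kappa^2$. Here
\[
 w_1=\tfrac12h_2-g_0,\quad B_2=\tfrac14h_3+\tfrac12g_0h_1+Dg_0-\tfrac32g_1,\quad
 m_2=\tfrac16h_3-\tfrac12g_1-\tfrac12h_1w_1.
\]
Let $S_1$ be the restriction of $\Xi-\gamma$ to the diagonal. Then, modulo $\kappa^4$,
\[
 \mathcal{S}=\Pi_0'(b)+h\Big(-\frac{B^2}2+\frac{h_1B^3}6+\frac{\kappa^2h_2}4+\frac{\kappa^3h_4}{18}\Big)
 +\eta\big(S_1+\kappa C_1+\kappa^2C_2\big),
\]
where
\begin{align*}
 C_1&=4u_2-u_1^2-\tfrac12k_0h_1-\tfrac12k_1,\\
 C_2&=16u_4-10u_1u_3-10u_2^2+13u_1^2u_2-\tfrac72u_1^4\\
 &\qquad-k_0m_2-\tfrac1{12}k_1h_2-\tfrac13k_2h_1-\tfrac12k_3+\tfrac12g_2.
\end{align*}
All these coefficients are polynomials in $\alpha,\beta,\varphi$. They are computed from (\ref{eq:ode}), starting with $h_1=3\alpha-\beta$ and $u_1=\alpha-\beta$, by the rules $h_{j+1}=Dh_j+h_1h_j$ and $(j+2)u_{j+1}=Du_j+2u_1u_j$. The results are
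\begin{align*}
 k_0&=2\alpha,\qquad k_1=3\alpha^2-\tfrac16\beta^2+\tfrac32\varphi,\qquad
 k_2=4\alpha^3-\tfrac23\alpha\beta^2+6\alpha\varphi+\tfrac83\beta\varphi,\\
 k_3&=5\alpha^4-\tfrac53\alpha^2\beta^2+\tfrac7{360}\beta^4+15\alpha^2\varphi+\tfrac{40}3\alpha\beta\varphi+\tfrac{51}{20}\beta^2\varphi+\tfrac{61}{120}\varphi^2,\\
 g_0&=\alpha^2-\tfrac16\beta^2-\tfrac12\varphi,\qquad g_1=2\alpha^3-\tfrac23\alpha\beta^2-\tfrac43\beta\varphi,\\
 g_2&=3\alpha^4-\tfrac53\alpha^2\beta^2+\tfrac7{120}\beta^4+3\alpha^2\varphi-\tfrac83\alpha\beta\varphi-\tfrac{47}{20}\beta^2\varphi+\tfrac{103}{120}\varphi^2,\\
 w_1&=5\alpha^2-4\alpha\beta+\tfrac23\beta^2+3\varphi,\\
 B_2&=\tfrac{31}2\alpha^3-\tfrac{31}2\alpha^2\beta+\tfrac{23}6\alpha\beta^2-\tfrac16\beta^3+18\alpha\varphi+\tfrac53\beta\varphi,\\
 m_2&=\tfrac32\alpha^3-\tfrac32\alpha^2\beta-\tfrac16\alpha\beta^2+\tfrac16\beta^3+8\alpha\varphi+\tfrac83\beta\varphi,\\
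 C_1&=-\tfrac32\alpha^2-5\alpha\beta+\tfrac74\beta^2+\tfrac{13}4\varphi,\\
 C_2&=-\tfrac{11}2\alpha^4-\tfrac{47}3\alpha^3\beta+\tfrac{57}4\alpha^2\beta^2-\tfrac43\alpha\beta^3-\tfrac49\beta^4\\
 &\qquad+\tfrac{113}4\alpha^2\varphi-5\alpha\beta\varphi-\tfrac1{12}\beta^2\varphi+\tfrac{41}{12}\varphi^2.
\end{align*}
Now write $\mathcal{S}=\Pi_0'(b)+\sum\eta^jS_j(\tau_b)$, where $\tau_b=c+B-\frac12h_1B^2+\cdots$. We have $DS_1=2u_1-k_0=-2\beta$, so $S_1=\frac12\log(z\Delta)$ up to a constant. Comparing the coefficients of $\kappa^2$ and $\kappa^3$ gives
\begin{align*}
 hS_2&=\tfrac14h_2-\tfrac12h_1^2-C_1-2\beta h_1=-2\varphi,\\
 h^2S_3&=h_1B_2-\tfrac16h_1^4-\tfrac1{18}h_4+C_2+w_1C_1+2\beta\big(B_2-\tfrac12h_1^3+w_1h_1\big)\\
 &\qquad+h_1^2D\beta+2w_1hS_2+h_1h\,DS_2\\
 &=\tfrac43\varphi\,(3\alpha\beta+5\beta^2-2\varphi)=\tfrac43h\,D(\beta\varphi/h).
\end{align*}
Since $\bar\Phi_j'=-S_j/2$, the first three formulas follow from (\ref{eq:ode}) and (\ref{eq:NY}). There are no constants of integration, because the coefficient of each $z^d$ is a multiple of a negative power of $b$. \done

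\section{Proof of the formula, and examples}\label{sec:end}

\noindent\emph{Proof of Theorem \ref{thm:main}:} Take the logarithm of (\ref{eq:adj}), multiply by $\ep_1\ep_2$, and insert (\ref{eq:P}), with $e_2=-\ep^2$. The terms of orders $\ep^0$ and $\ep^2$ give
\begin{align*}
 -2\sum\eta^jF_j'&\equiv\sum\eta^j\bar\Phi_j+\tfrac16\eta^3\,\overline{\partial_b^2\Phi_1}+\eta^2(\Omega_0+\eta\bar\Omega_1)&&\pmod{\eta^4},\\
 2(U_0+\eta U_1)'&\equiv\tfrac13(F_0+\eta F_1)'''+\Omega_0+\eta\bar\Omega_1+\tfrac12\eta\,\overline{\partial_b^2\Phi_1}&&\pmod{\eta^2}.
\end{align*}
The term $\ep_1\ep_2\Omega^*$ does not contribute, since $\Omega^*$ is independent of $b$ modulo $\eta$. By (\ref{eq:NY}) and Proposition \ref{prop:diag},
\begin{gather*}
 F_0'''=\tfrac14\log(-p/x)=\log G-2\log\vartheta,\qquad F_1''=3\Omega_0,\\
 F_2'=-\log\Theta_2-\tfrac12\Omega_0,\qquad F_3=\tfrac13\log\Theta_2+\tfrac16\log\Theta_4,\\
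 U_0'=\tfrac12\Omega_0+\tfrac16F_0''',\qquad U_1=\tfrac12\Omega_0+\tfrac1{24}\log G-\tfrac13\log\Theta_2.
\end{gather*}
Proposition \ref{prop:mac} now gives $\Psi=\frac12\log\mathsf{M}(p^2)$.

In Proposition \ref{prop:local}, $\eta$ is replaced by $K$ and $b$ by $m-H$. So $\log\sum N_dx^d$ equals
\[
 -\tfrac16H^3F_0'''+\tfrac12KH^2F_1''-K^2HF_2'+K^3F_3-Hc_2U_0'+Kc_2U_1+(c_3+Kc_2)\Psi.
\]
Substitute $\Omega_0=\frac13\log\Theta_0-\frac16\log G$ and collect terms. The exponents of $\vartheta$, $\mathsf{M}$ and the $\Theta_j$ are as stated. The coefficient of $-\log G$ is
\[
 \tfrac16H^3+\tfrac14KH^2+\tfrac1{12}(K^2+c_2)H+\tfrac1{24}Kc_2,
\]
which is $\chi(K+H)=\chi(L)$ by Riemann--Roch. \done

We close with two examples, which also test the formula independently of its proof.

\begin{exmp}
For $d\leq3$ the Hilbert scheme of $\A^3$ is smooth, and localization at the monomial ideals gives
\[
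 P=\frac zm-\frac{z^2}{2m^2\prod_i(m+\ep_i)}+\frac{8z^3}{3m^3\prod_i(m+\ep_i)(m+2\ep_i)}+\cdots.
\]
This agrees with the series found above. For instance, it gives
\[
 F_3=x-32x^2+\tfrac{3376}3x^3+\cdots=-p-8p^2-\tfrac{100}3p^3+\cdots,
\]
which is the expansion of $\frac13\log\Theta_2+\frac16\log\Theta_4$.
\end{exmp}

\begin{exmp}
Let $X=\mathbb{P}^3$ and $L=\mathcal{O}(n-4)$. The theorem reads
\[
 \sum N_dx^d=G^{-\binom{n-1}3}\,\vartheta^{(n^3+6n)/3}\,\mathsf{M}(p^2)^{-10}\,
 \Theta_0^{-2n^2+5n/3-4}\,\Theta_2^{16n-40/3}\,\Theta_4^{-32/3}.
\]
For $L=\mathcal{O}(3)$ the logarithm is $27x-\frac{379}2x^2+2136x^3-\frac{114371}4x^4+\cdots$, so that
\[
 N_1=27,\qquad N_2=175,\qquad N_3=300,\qquad N_4=105.
\]
Here $L$ is $3$-very ample, and a general sum of four cubes has a unique decomposition. So $N_4$ is the degree of the closure of the orbit of the Fermat cubic surface, and $105$ is the known value. This is the first case in which the Hilbert scheme is singular.
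\end{exmp}

\begin{thebibliography}{99}
\bibitem{AKL} N. Arbesfeld, M. Kool and W. Lim, \emph{The geometry of Nekrasov's gauge origami theory}, arXiv:2602.00984.
\bibitem{BF} K. Behrend and B. Fantechi, \emph{Symmetric obstruction theories and Hilbert schemes of points on threefolds}, Algebra Number Theory \textbf{2} (2008), 313--345.
\bibitem{Ber} G. B\'erczi, \emph{Tautological integrals on Hilbert scheme of points I}, preprint, 2023.
\bibitem{BGLP} M. Bill\'o, L. Gallot, A. Lerda and I. Pesando, \emph{F-theoretic vs microscopic description of a conformal $N=2$ SYM theory}, arXiv:1008.5240.
\bibitem{Choi} D. Choi, \emph{Degree of the 3-secant variety}, arXiv:2302.00913.
\bibitem{ChoiPark} D. Choi and J. Park, \emph{Hilbert polynomials of the first and second secant varieties}, arXiv:2605.29418.
\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
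\bibitem{Don} S. K. Donaldson, \emph{Instantons and geometric invariant theory}, Comm. Math. Phys. \textbf{93} (1984), 453--460.
\bibitem{FMP} F. Fucito, J. F. Morales and R. Poghossian, \emph{Exotic prepotentials from D$(-1)$D$7$ dynamics}, arXiv:0906.3802.
\bibitem{GNY} L. G\"ottsche, H. Nakajima and K. Yoshioka, \emph{Instanton counting and Donaldson invariants}, J. Differential Geom. \textbf{80} (2008), 343--390.
\bibitem{Huib} M. E. Huibregtse, \emph{Some syzygies of the generators of the ideal of a border basis scheme}, arXiv:0908.0509.
\bibitem{Iar} A. Iarrobino, \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. \textbf{285} (1984), 337--378.
\bibitem{Kle} H. Kleppe, \emph{Deformation of schemes defined by vanishing of Pfaffians}, J. Algebra \textbf{53} (1978), 84--92.
\bibitem{KMR} J. O. Kleppe and R. M. Mir\'o-Roig, \emph{The dimension of the Hilbert scheme of Gorenstein codimension 3 subschemes}, J. Pure Appl. Algebra \textbf{127} (1998), 73--82.
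\bibitem{Lehn} M. Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. \textbf{136} (1999), 157--207.
\bibitem{Li} J. Li, \emph{Zero dimensional Donaldson--Thomas invariants of threefolds}, Geom. Topol. \textbf{10} (2006), 2117--2171.
\bibitem{LNS} A. Losev, N. Nekrasov and S. Shatashvili, \emph{Issues in topological gauge theory}, Nuclear Phys. B \textbf{534} (1998), 549--611.
\bibitem{MOP} A. Marian, D. Oprea and R. Pandharipande, \emph{The combinatorics of Lehn's conjecture}, J. Math. Soc. Japan \textbf{71} (2019), 299--308.
\bibitem{NY1} H. Nakajima and K. Yoshioka, \emph{Instanton counting on blowup I}, Invent. Math. \textbf{162} (2005), 313--355.
\bibitem{NY2} H. Nakajima and K. Yoshioka, \emph{Lectures on instanton counting}, arXiv:math/0311058.
\bibitem{Nek} N. Nekrasov, \emph{Magnificent four}, arXiv:1712.08128.
\bibitem{OT} J. Oh and R. P. Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. \textbf{172} (2023), 1333--1409.
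\bibitem{Oko} A. Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, IAS/Park City Math. Ser. \textbf{24} (2017), 251--380.
\bibitem{Ren} J. V. Rennemo, \emph{Universal polynomials for tautological integrals on Hilbert schemes}, Geom. Topol. \textbf{21} (2017), 253--314.
\bibitem{TW} C. Teleman and C. Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. \textbf{170} (2009), 495--527.
\bibitem{Tho} R. W. Thomason, \emph{Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68} (1992), 447--462.
\bibitem{Voisin} C. Voisin, \emph{Segre classes of tautological bundles on Hilbert schemes of surfaces}, Algebr. Geom. \textbf{6} (2019), 186--195.
\bibitem{Zam} Al. B. Zamolodchikov, \emph{Conformal symmetry in two dimensions: an explicit recurrence formula for the conformal partial wave amplitude}, Comm. Math. Phys. \textbf{96} (1984), 419--422.
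\end{thebibliography}

\end{document}
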